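\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand\bR{\mathbb{R}}
\newcommand\bT{\mathbb{T}}
\newcommand\bZ{\mathbb{Z}}
\newcommand\cC{\mathcal{C}}
\newcommand\cE{\mathcal{E}}
\newcommand\cK{\mathcal{K}}
\newcommand\cL{\mathcal{L}}
\newcommand\cQ{\mathcal{Q}}
\newcommand\jb[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Persistent singularities for the Landau equation]{Persistent singularities of weak solutions to the Landau equation with Coulomb and soft potentials}
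\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that weak solutions to the spatially inhomogeneous Landau equation with finite mass, energy, and entropy need not become regular. For the Coulomb potential, and for every other soft potential, we construct a solution that is unbounded, at every time, near every point of a prescribed compact set $\Sigma\subset\bT^3$, and is smooth away from $\Sigma$. All sets of upper Minkowski dimension less than two are admissible, and so are some sets of Hausdorff dimension two. The solution is a strong limit of classical solutions, obeys the local conservation laws and the entropy inequality, has no defect measure, and may start arbitrarily close to a Maxwellian. If $\Sigma$ is a point, the energy density is bounded, and the mass and entropy densities lie in $L_p$ for all $p<3$.
\end{abstract}

\maketitle

\tableofcontents

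\section{Introduction and the main results}

Let $\bT^3=\bR^3/\bZ^3$. The variables are $t\ge0$, $x\in\bT^3$, and $v\in\bR^3$, and $Y=\partial_t+v\cdot D_x$ is the transport operator. We fix $\gamma\in[-3,0)$. The value $\gamma=-3$ corresponds to the Coulomb interaction.

We ask whether collisions regularize the weak solutions to the Landau equation
\begin{equation}\label{1.1}
Yf=\cQ(f,f):=\dv_v\int_{\bR^3}a(v-v_*)\big(f(v_*)D_vf(v)-f(v)D_vf(v_*)\big)\,dv_*,
\end{equation}
where
$$
a(w)=|w|^{\gamma+2}\Pi(w),\qquad \Pi(w)=I-|w|^{-2}w\otimes w,
$$
and we show that, in general, they do not.

\subsection{Notation and assumptions}
We write $\jb{v}=(1+|v|^2)^{1/2}$. Open balls are denoted by $B_r(x)$, and $B_r=B_r(0)$. Matrices carry the operator norm. Sets and functions on $\bT^3$ are identified with their periodic lifts to $\bR^3$. For $h=h(v)$, put
$$
A[h]=a*h,\qquad b[h]=(-2|w|^\gamma w)*h,\qquad
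c[h]=\begin{cases}2(\gamma+3)|w|^\gamma*h,&\gamma>-3,\\ 8\pi h,&\gamma=-3.\end{cases}
$$
In this notation,
\begin{equation}\label{1.2}
\cQ(h,P)=A[h]:D_v^2P+c[h]P=\dv_v(A[h]D_vP)-b[h]\cdot D_vP+c[h]P,
\end{equation}
so that \eqref{1.1} is a kinetic Kolmogorov-Fokker-Planck (KFP) equation whose coefficients depend on the solution. We have
\begin{equation}\label{1.3}
a(w)\xi\cdot\xi=|w|^\gamma|w\times\xi|^2.
\end{equation}
Hence a positive lower bound for $h\ge0$ on one ball makes $A[h]$ uniformly positive definite on bounded sets.

Two objects are prescribed: the singular set $\Sigma$ and a background distribution $g$.

\begin{assumption}\label{as1}
The set $\Sigma\subset\bT^3$ is compact and nonempty, and $d(x):=\dist(x,\Sigma)$ satisfies
$$
\sup_{0<r<1/2}r^{-1}|\log r|^{24}\,|\{x\in\bT^3:d(x)<r\}|<\infty.
$$
\end{assumption}

\begin{remark}
Assumption \ref{as1} holds whenever the upper Minkowski dimension of $\Sigma$ is less than $2$. It also holds for $\Sigma=C\times\bT\times\{0\}$, where $C$ is the symmetric Cantor set whose $n$th generation consists of $2^n$ intervals of length $2^{-n-1}(n+1)^{-24}$. This $\Sigma$ has Hausdorff dimension $2$. The exponent $24$ has not been optimized.
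\end{remark}

\begin{assumption}\label{as2}
The function $g=g(x,v)$ is nonnegative, and $e^{|v|^2/4}g\in H^n(\bT^3\times\bR^3)$ for every $n$.
\end{assumption}

The main examples are $g=0$ and the Maxwellian $g=e^{-|v|^2/2}$.

\subsection{Weak solutions}
Since we construct a counterexample, we use a restrictive notion of solution. It combines the requirements on Villani's H-solutions \cite{V98} with those on renormalized solutions \cite{Li94,V96,AV04}, and it allows no defect measure. A star denotes evaluation at $(t,x,v_*)$, and
$$
\Xi=f_*D_vf-f(D_vf)_*.
$$

\begin{definition}\label{def}
Let $f\in C([0,T);L_1(\bT^3\times\bR^3))$ be such that $f(t,x,\cdot)$ is positive and $C^1$ for a.e.\ $(t,x)$. We call $f$ a weak solution to Eq.~\eqref{1.1} with the initial datum $f_0=f(0)$ if the following conditions hold.

$(a)$ The integral $\int f(\jb v^2+|\log f|)\,dxdv$ is bounded in $t$, and for all $t<T$,
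\begin{equation}\label{1.4}
\int f(t)\log f(t)\,dxdv+\frac12\int_0^t\!\!\int\frac{a(v-v_*)\Xi\cdot\Xi}{ff_*}\,dxdvdv_*ds\le\int f_0\log f_0\,dxdv.
\end{equation}

$(b)$ If $\varphi$ is smooth, and $\jb v^{-3}\varphi$, $\jb v^{-3}Y\varphi$, $D_v^2\varphi$ are bounded, then for all $t<T$,
\begin{equation}\label{1.5}
\begin{aligned}
&\int\big(f(t)\varphi(t)-f_0\varphi(0)\big)\,dxdv-\int_0^t\!\!\int fY\varphi\,dxdvds\\
&\qquad=-\frac12\int_0^t\!\!\int a(v-v_*)\Xi\cdot\big(D_v\varphi-(D_v\varphi)_*\big)\,dxdvdv_*ds,
\end{aligned}
\end{equation}
where all the integrals converge absolutely.

$(c)$ For $\Theta(s)=s/(1+\delta s)$, $\delta>0$, the identity
\begin{equation}\label{1.6}
\begin{aligned}
Y\Theta(f)&=D_{v_iv_j}\big(A^{ij}[f]\Theta(f)\big)-2\dv_v\big(b[f]\Theta(f)\big)\\
&\quad+c[f]\big(f\Theta'(f)-\Theta(f)\big)-\Theta''(f)A[f]D_vf\cdot D_vf
\end{aligned}
\end{equation}
holds in the sense of distributions on $(0,T)\times\bT^3\times\bR^3$.
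\end{definition}

Because $a(w)w=0$, condition $(b)$ contains the local conservation laws for mass, momentum, and energy.

\noindent\textbf{Convention.} The letter $N$ stands for positive constants whose value may differ at each occurrence. Their dependence on $\gamma$ is never displayed.

\subsection{Main results}

\begin{theorem}\label{main}
Let $\gamma\in[-3,0)$, $\varepsilon>0$, and let Assumptions \ref{as1} and \ref{as2} be satisfied. Then there exist $T>0$ and a weak solution $f$ to Eq.~\eqref{1.1} on $[0,T)$ with the following properties.

$(i)$ The initial datum $f_0$ equals $g$ where $d(x)\ge\varepsilon$, and
$$
\int\big(\jb v^2|f_0-g|+|f_0\log f_0-g\log g|\big)\,dxdv<\varepsilon.
$$

$(ii)$ For every $t\in[0,T)$ and every $x_0\in\Sigma$, the function $f(t,\cdot)$ is not square integrable in any neighborhood of $(x_0,0)$, and the mass density $\int f(t,\cdot,v)\,dv$ is essentially unbounded in every neighborhood of $x_0$.

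$(iii)$ The function $f$ is positive and infinitely differentiable in $(0,T)\times(\bT^3\setminus\Sigma)\times\bR^3$. For every $\delta>0$, the function $e^{|v|^2/32}f$ is bounded on $\{d(x)+|v|\ge\delta\}$. With a constant $N$ independent of $t$ and $x$,
$$
\int|v|^2f\,dv\le N,\qquad\int f(1+|\log f|)\,dv\le N\,\frac{(1+|\log d(x)|)^{22}}{d(x)}.
$$

$(iv)$ There are solutions $f^k\in C^\infty([0,T]\times\bT^3\times\bR^3)$ to Eq.~\eqref{1.1} with Gaussian decay in $v$ such that $f^k(t)\to f(t)$ in $L_1$ for every $t<T$.
\end{theorem}

Thus the set of points near which $f$ is unbounded is exactly $[0,T)\times\Sigma\times\{0\}$. Its projection to the $(t,x)$ space can have Hausdorff dimension $3$. If $\Sigma$ is a point, we get the following statement.

\begin{corollary}\label{cor}
For every $\gamma\in[-3,0)$, Eq.~\eqref{1.1} has a weak solution on some interval $[0,T)$ such that
$$
\sup_{t<T}\int|v|^2f\,dv\in L_\infty(\bT^3),\qquad\sup_{t<T}\int f(1+|\log f|)\,dv\in\bigcap_{p<3}L_p(\bT^3),
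$$
and $f(t)\notin L_{2,\mathrm{loc}}$ for every $t\in[0,T)$.
\end{corollary}

\begin{remark}
The equation is invariant under $f\mapsto\kappa f(\kappa t,\kappa x,v)$, and on the whole space this map preserves the $L_3$ norm of the mass density. So Corollary \ref{cor} covers all the exponents that are supercritical for this scaling. The equation is also invariant under $f\mapsto\kappa^{2+\gamma}f(t/\kappa,x,\kappa v)$. Consequently, for a given $\Sigma$, solutions with the properties $(ii)$--$(iv)$ exist on any prescribed finite time interval.
\end{remark}

\begin{remark}
Our initial datum is itself singular on $\Sigma$, so the theorem does not decide whether smooth data can lead to a blow-up. Uniqueness of weak solutions is not known for such data, and we make no claim about other solutions issued from $f_0$.
\end{remark}

We know of no earlier example, for any soft potential, of a weak solution with finite mass, energy, and entropy that fails to be locally bounded at positive times.

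Here is the mechanism. A very cold gas hardly moves, so it can keep a singularity if nothing heats it. The obstacle is that solutions to \eqref{1.1} become positive instantly \cite{HST19}, and any fixed amount of warm gas diffuses the sufficiently cold parts. We therefore surround $\Sigma$ by a shield of cold gas with density of order $d(x)^{-1}$, up to logarithms. The shield has finite mass, but its friction stops the particles that travel toward $\Sigma$.

The main difficulty is to control the shield. A gas with density $n$ and thermal speed $\theta$ has collision frequency $n\theta^\gamma$. For $\gamma<0$ this frequency tends to infinity near $\Sigma$, so the collision term cannot be treated as a perturbation on any time interval. We build the shield from many separated clouds, each of which is initially a traveling Maxwellian, that is, an exact solution. The proof then closes a loop of three estimates.
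\begin{itemize}
\item[--] If little gas reaches a cloud, the entropy relative to its Maxwellian stays small, whatever the collision frequency is.
\item[--] The H\"older estimate for KFP equations, used at the scale of the mean free path, turns this into pointwise closeness to the Maxwellian.
\item[--] Clouds that are close to Maxwellians exert friction. If every long enough segment meets a cloud, then a barrier shows that very little gas reaches the inner clouds.
\end{itemize}
The second estimate loses a power of $d(x)$, and the third one gains more than any power.

\subsection{Motivations}
\textit{Linear KFP theory.} Solutions to linear KFP equations with bounded nondegenerate coefficients are H\"older continuous \cite{GIMV}; see \cite{HZ26} for the nondivergence form. Dong and Yastrzhembskiy \cite{DY22,DY24} proved $L_p$ estimates when the coefficients are, in addition, VMO in $(x,v)$. One of the applications named in \cite{DY24} is the regularity problem for the Landau equation. To apply any of these estimates to \eqref{1.2}, one must first know that $A[f]$ is bounded and nondegenerate. Theorem \ref{main} shows that the evolution does not create this information from the physical bounds on the data.

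\textit{Conditional regularity.} In the program surveyed in \cite{M18}, the missing information is assumed, in the form of pointwise bounds on the mass, energy, and entropy densities. By Corollary \ref{cor}, regularity does not follow from a pointwise bound on the energy density together with $L_p$ bounds, $p<3$, on the other two.

\subsection{Related works}
\textit{Weak solutions.} Lions \cite{Li94} proved that the Landau equation has a compactifying effect in $L_1$. Global renormalized solutions with a defect measure were constructed in \cite{V96,AV04}. In the spatially homogeneous Coulomb case, the singular times of suitable solutions were shown to have dimension at most $1/2$ in \cite{GGIV}. Guillen and Silvestre \cite{GS25} then excluded blow-up, and data with finite entropy and a few moments are now known to generate solutions that are smooth for all $t>0$ \cite{Ji24,DGGL}. Our solutions, by contrast, have no regular time at all.

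\textit{Smoothing in the inhomogeneous case.} Under pointwise hydrodynamic bounds, solutions are bounded if $\gamma>-2$ \cite{CSS}, bounded solutions are H\"older continuous \cite{GIMV}, and those with Gaussian decay are smooth \cite{HS20}. The lower bound on the mass density and the bound on the entropy density were removed in \cite{HST19}, and bounded measurable data were treated in \cite{HST20}. See \cite{GHS26} for recent continuation criteria.

\textit{Singularities.} The closest result is \cite{BCG26}, where a blow-up from smooth data is obtained for very hard potentials, which lie outside the physical range, from an implosion for the Euler equations. Certain self-similar blow-ups are excluded in \cite{BGS}. For the hard-sphere Boltzmann equation, nonuniqueness for data with finite mass, energy, and entropy is shown in the preprint \cite{OA26}.

\textit{Borrowed tools.} Traveling Maxwellians are classical; see \cite{BGGL,CL26}. Gaussian barriers and time-dependent Gaussian weights are used in \cite{CSS,HST19}. The passage from integral to pointwise smallness by the De Giorgi theory appears in \cite{KGH}. Separated sets that come close to every long segment are known as uniformly discrete dense forests \cite{SW16,Al18}. That damping is effective as soon as every ray meets it is the idea of geometric control; see \cite{BS13} for a kinetic version. Our lower bounds away from $\Sigma$ adapt the mass spreading argument of \cite{HST19,HST20}.

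\subsection{Organization of the paper}
Section \ref{s2} quantifies the friction exerted by an almost Maxwellian gas. In Section \ref{s3} we place the clouds and construct the exponent of the barrier. Section \ref{s4} contains the main estimate, which is uniform in the number of layers of the shield. We pass to the limit in Section \ref{s5}. The quoted results and two auxiliary lemmas are in the Appendix.

\section{Pointwise estimate for the collision operator}\label{s2}

In this section all functions depend only on a velocity variable $u\in\bR^3$.

\begin{definition}
A \emph{profile with rate} $\beta\in[0,1/8]$ is the function $P=\jb u^{-8}e^{-\beta|u|^2}$. Any function
\begin{equation}\label{2.1}
P=\jb u^{-8}e^{-s(u)},\qquad\text{where}\quad\jb u|Ds|+\jb u^2|D^2s|\le1,
\end{equation}
is also called a profile, with rate $\beta=0$.
\end{definition}

\begin{proposition}\label{p2}
Let $\Lambda\ge1$, $0\le h\le\Lambda\jb u^{-8}$, and let $P$ be a profile with rate $\beta$.

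$(i)$ One has $\cQ(h,P)\le N\Lambda(1+\beta|u|^2)P$, where $N$ depends only on $\gamma$.

$(ii)$ There is $R=R(\Lambda)\ge1$ such that, if $|h-e^{-|u|^2}|\le e^{-R^2}$ in $B_R$, then
$$
\cQ(h,P)\le-|u|^\gamma P\qquad\text{for }|u|\ge R.
$$
\end{proposition}

We begin with the behavior of the coefficients.

\begin{lemma}\label{l2}
Let $0\le h\le\Lambda\jb u^{-8}$, $\mu_0=\int h\,du$, and $\mu_2=\int|u|^2h\,du$. Then
\begin{equation}\label{2.2}
|A[h]|+A[h]u\cdot u\le N\Lambda\jb u^{\gamma+2},\qquad|b[h]|\le N\Lambda\jb u,\qquad0\le c[h]\le N\Lambda.
\end{equation}
Moreover, as $|u|\to\infty$, uniformly in $h$ for fixed $\Lambda$,
\begin{equation}\label{2.3}
\begin{gathered}
A[h]=|u|^{\gamma+2}\big(\mu_0\Pi(u)+o(1)\big),\qquad A[h]u\cdot u\le|u|^{\gamma+2}(\mu_2+o(1)),\\
c[h]\le|u|^\gamma(6\mu_0+o(1)).
\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
Since $a(w)w=0$,
$$
a(u-u_*)u\cdot u=a(u-u_*)u_*\cdot u_*\le|u-u_*|^{\gamma+2}|u_*|^2.
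$$
For $\alpha\in(-3,2]$ we have
$$
\int\frac{|u-u_*|^\alpha}{\jb{u_*}^6}\,du_*\le N\jb u^\alpha,\qquad\int_{|u_*|>|u|^{1/2}}\frac{|u-u_*|^\alpha}{\jb{u_*}^6}\,du_*=o(|u|^\alpha).
$$
Indeed, for $|u|\ge1$ the ball $|u-u_*|\le|u|/2$ contributes $O(|u|^{\alpha-3})$, and outside this ball $|u-u_*|^\alpha\le N|u|^\alpha\jb{u_*}^2$. The first bound gives \eqref{2.2}. The second gives \eqref{2.3}, because for $|u_*|\le|u|^{1/2}$ one has $|u-u_*|/|u|\to1$ and $\Pi(u-u_*)-\Pi(u)\to0$ uniformly. When $\gamma=-3$, the statements about $c[h]=8\pi h$ are immediate.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p2}]
For $e^{-|u|^2}$ one has $\mu_0=\pi^{3/2}$ and $\mu_2=3\mu_0/2$. In $(ii)$, the moments of $h$ differ from these by at most $N(R^5e^{-R^2}+\Lambda R^{-3})$. So for large $R$ we may use that $\mu_0\ge1$ and $\mu_2\le2\mu_0$.

\textit{Case $P=\jb u^{-8}e^{-\beta|u|^2}$.} Put $\kappa=8\jb u^{-2}+2\beta$. Then
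$$
P^{-1}D^2P=(\kappa^2+16\jb u^{-4})u\otimes u-\kappa I,\qquad16\jb u^{-4}\le\kappa^2/4,
$$
and therefore
$$
P^{-1}\cQ(h,P)\le\kappa\big(\tfrac54\kappa A[h]u\cdot u-\tr A[h]\big)+c[h].
$$
Now $(i)$ follows from \eqref{2.2} and $\kappa^2\jb u^2\le N(1+\beta|u|^2)$. For large $|u|$ we have $\kappa\le0.3$, so by \eqref{2.3} the expression in the parentheses is at most $-\mu_0|u|^{\gamma+2}$. As $\kappa|u|^2\ge8-o(1)$, the right-hand side is at most $\mu_0|u|^\gamma(-2+o(1))$, uniformly in $\beta$. This proves $(ii)$.

\textit{Case \eqref{2.1}.} Here $|D^2P|\le N\jb u^{-2}P$, which gives $(i)$. Furthermore,
$$
P^{-1}\Pi(u):D^2P=-16\jb u^{-2}-\Pi(u):D^2s+|\Pi(u)Ds|^2\le-13\jb u^{-2}.
$$
By \eqref{2.3}, $P^{-1}\cQ(h,P)\le\mu_0|u|^\gamma(-7+o(1))$, and $(ii)$ follows.
\end{proof}

We will use Proposition \ref{p2} together with the scaling identity
\begin{equation}\label{2.4}
\cQ\big(h(\cdot/\theta),P(\cdot/\theta)\big)(v)=\theta^{3+\gamma}\cQ(h,P)(v/\theta),\qquad\theta>0.
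\end{equation}

\section{Construction of the shield}\label{s3}

For $j\ge1$, denote
$$
r_j=2^{-j},\quad\ell_j=4^{-j},\quad\theta_j=8^{-j},\quad n_j=j^{21}2^j,\quad U_j=\{1.2\,r_j<d(x)<1.8\,r_j\}.
$$
The layers $U_j$ are disjoint. The clouds in $U_j$ will have size $\ell_j$, thermal speed $\theta_j$, and density of order $n_j$. By mollifying an indicator function, we find $\psi_j\in C^\infty(\bT^3;[0,1])$ with
$$
\psi_j=1\text{ on }\{d\le1.4\,r_j\},\qquad\psi_j=0\text{ on }\{d\ge1.6\,r_j\},\qquad|D^n\psi_j|\le N(n)r_j^{-n}.
$$
We also fix $\chi_0\in C_0^\infty(B_2;[0,1])$ equal to $1$ on $B_1$.

The next proposition provides the centers of the clouds, and a small modification of $\psi_j$ which, along free trajectories, varies essentially only inside the clouds.

\begin{proposition}\label{p3}
For all sufficiently large $j$, there are a finite set $\cC_j\subset\bT^3$ and a function $\sigma_j\in C^\infty(\bT^3\times\bR^3)$ with the following properties.

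$(i)$ The balls $B_{2j^2\ell_j}(y)$, $y\in\cC_j$, are disjoint and lie in $U_j$. If $d(x)=1.5\,r_j$, then $\dist(x,\cC_j)\le j^{10}\ell_j$.

$(ii)$ One has $\sigma_j=\psi_j$ for $x$ outside a compact subset of $U_j$, and
$$
|\sigma_j-\psi_j|+(\theta_j^2+|v|^2)^{1/2}|D_v\sigma_j|+(\theta_j^2+|v|^2)|D_v^2\sigma_j|\le j^{-2}.
$$

$(iii)$ With an absolute constant $N$,
$$
|v\cdot D_x\sigma_j|\le j^{-2}+Nj^{10}2^j|v|\,1_{\dist(x,\cC_j)<6\ell_j}.
$$
\end{proposition}

\begin{lemma}\label{l3}
For all sufficiently large $j$, there is a set $\Gamma\subset\bT^3$ whose points are at mutual distances greater than $4j^2\ell_j$, and such that every segment of length $j^{10}\ell_j/2$ passes within distance $2\ell_j$ of $\Gamma$.
\end{lemma}

\begin{proof}
We measure lengths in units of $\ell_j$, so that the torus has period $4^j$, and we put $K=j^2$. Mark the points of $(\bZ/4^j\bZ)^3$ independently with probability $K^{-3}$. Let $\Gamma$ consist of the marked points that have no other marked point within distance $4K$. A given lattice point lies in $\Gamma$ with probability at least
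$$
K^{-3}(1-K^{-3})^{(9K)^3}\ge N^{-1}K^{-3}.
$$
These events are independent for points at mutual distances greater than $8K$.

Let $p,q\in\bZ^3$ satisfy $K^5/3\le|p-q|\le K^5$. On $[p,q]$ take $\lfloor K^4/30\rfloor$ points spaced $10K$ apart, and replace each of them by a lattice point within distance $1$. Since $4^j>4K^5$, the mutual distances of these lattice points on the torus exceed $8K$. The probability that none of them lies in $\Gamma$ is thus at most $e^{-K/N}$. Modulo periods, there are at most $N64^jK^{15}$ pairs $(p,q)$, and $64^jj^{30}e^{-j^2/N}\to0$. So for large $j$, there is an outcome in which all the segments $[p,q]$ pass within distance $1$ of $\Gamma$. Finally, the endpoints of any segment of length $K^5/2$ are within distance $1$ of such a pair.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p3}]
We omit the index $j$ in $r_j,\ell_j,\theta_j,\psi_j$, and put $L=j^{10}\ell$. Note that $L/r\to0$. By Lemma \ref{l3}, the set
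$$
\cC_j=\Gamma\cap\{1.3\,r<d<1.7\,r\}
$$
satisfies $(i)$. For unit vectors $\omega$, define
$$
q(x)=\sum_{y\in\Gamma}\chi_0\Big(\frac{x-y}{3\ell}\Big),\qquad Z(x,\omega)=\int_0^Lq(x+s\omega)\,ds,\qquad E(x,\omega)=\frac{\omega\cdot D\psi(x)}{Z(x,\omega)}.
$$
We have $0\le q\le1$, and $Z\ge\ell$ by Lemma \ref{l3}. Hence $|E|\le N/(r\ell)$. Next, set
$$
\phi(x,\omega)=\int_0^L\!\!\int_0^sE(x-s'\omega,\omega)\,q\big(x+(s-s')\omega\big)\,ds'ds,
$$
so that $|\phi|\le NL^2/(r\ell)=Nj^{20}2^{-j}$. All the shifts in these formulas have length at most $j^{10}\ell$. Therefore each application of $\ell D_x$, or of the spherical gradient $D_\omega$, worsens the bounds for $Z$, $E$, and $\phi$ at most by a power of $j$. This gives
\begin{equation}\label{3.1}
|\phi|+\ell|D_x\phi|+|D_\omega\phi|+|D_\omega^2\phi|\le j^N2^{-j}.
\end{equation}

The operator $\omega\cdot D_x$ acts on the integrand of $\phi$ as $-\partial_{s'}$. Consequently,
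$$
\omega\cdot D_x\phi=E(x,\omega)Z(x,\omega)-q(x)\int_0^LE(x-s\omega,\omega)\,ds,
$$
and, since $EZ=\omega\cdot D\psi$,
\begin{equation}\label{3.2}
|\omega\cdot D_x(\psi-\phi)|\le Nj^{10}2^jq(x).
\end{equation}
Both $\phi$ and $D\psi$ vanish outside $\{1.4\,r-L\le d\le1.6\,r+L\}$. In this set, $q(x)\ne0$ implies that $\dist(x,\cC_j)<6\ell$.

We define
$$
\sigma_j(x,v)=\psi(x)-\big(1-\chi_0(v/\theta)\big)\phi(x,v/|v|).
$$
The last term vanishes for $|v|\le\theta$, so $(ii)$ follows from \eqref{3.1}. For $|v|\ge2\theta$, $(iii)$ follows from \eqref{3.2}. For $|v|\le2\theta$, \eqref{3.1} gives $|v\cdot D_x\sigma_j|\le N\theta j^N2^j\le j^{-2}$.
\end{proof}

\section{Uniform estimate for the approximate solutions}\label{s4}

Fix $H\ge1$ such that
\begin{equation}\label{4.1}
\max\{g(x,v),\,2e^{-|v|^2}\}\le H\jb v^{-8}e^{-|v|^2/8},
\end{equation}
and let $R$ be the number from Proposition \ref{p2} $(ii)$ with $\Lambda=8H$. Let $J$ be a large integer. In this section, the constants $N$ depend only on $\gamma$ and $H$, and the constants $N_J$ may also depend on $J$. Inequalities that are true for all large $j$ are used for $j\ge J$ without further comment.

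For $j>J$ and $y\in\cC_j$, we call $B_{2j^2\ell_j}(y)$ a \emph{cell} and $B_{6\ell_j}(y)$ its \emph{core}. In this cell we put
$$
m(x)=n_j\theta_j^{-3}e^{-|x-y|^2/\ell_j^2},\qquad\nu(x)=m(x)\theta_j^{3+\gamma},\qquad\chi(x)=\chi_0\Big(\frac{x-y}{j^2\ell_j}\Big).
$$
Outside the cells, $m=\nu=\chi=0$. By \eqref{2.4}, $\nu$ is the local collision frequency. Note that $\nu>1$ in the cores. Our initial datum is
\begin{equation}\label{4.2}
f_0=(1-\psi_{J-1})g+\sum_{j>J}1_{U_j}\,\chi m\,e^{-|v|^2/\theta_j^2}.
\end{equation}
The layer $U_J$ is left empty. For $k>J$, let $f_0^k$ be obtained by keeping only the terms with $j\le k$. Theorem \ref{tA1} provides a smooth solution $f^k$ with this datum.

\begin{theorem}\label{t4}
For every sufficiently large $J$, there is $T\in(0,1)$ such that, for all $k>J$, the solution $f^k$ exists on $[0,T]$ and satisfies
\begin{equation}\label{4.3}
f^k\le G:=N_Je^{-|v|^2/32}+2H\sum_{j>J}1_{U_j}\,n_j\theta_j^{-3}e^{-|v|^2/(16\theta_j^2)}.
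\end{equation}
Furthermore, for $J<j\le k$ and $y\in\cC_j$,
\begin{equation}\label{4.4}
f^k\ge n_j\theta_j^{-3}/6\qquad\text{in }[0,T]\times B_{\ell_j}(y)\times B_{\theta_j/4}.
\end{equation}
\end{theorem}

For the rest of the section we fix $k$, write $f=f^k$, and discard the cells with $j>k$, setting $m=\nu=\chi=0$ there.

Let $j(x)$ be the integer $j\in[J,k]$ for which $r_j\le d(x)<2r_j$. We set $j(x)=J$ if $d(x)\ge2r_J$, and $j(x)=k$ if $d(x)<r_k$. By interpolating between $\theta_{j+1}$ and $\theta_j$ in $\{r_j<d<1.2\,r_j\}$, we find $\theta\in C^\infty(\bT^3)$ such that
$$
\theta=\theta_j\text{ in }U_j\quad(J\le j\le k),\qquad\theta_{j(x)}/8\le\theta(x)\le\theta_{j(x)},\qquad|D\theta|\le1.
$$
Denote
$$
u=v/\theta(x),\qquad S(x,v)=\sum_{j=J}^kj^2\sigma_j(x,v),\qquad W=2H\big(\theta^{-8}e^{-S}+\chi m\big)\jb u^{-8}.
$$
Near any $x$, at most one term of $S$ is nonconstant. Thus, by Proposition \ref{p3} $(ii)$, for each fixed $x$ the function $\jb u^{-8}e^{-S}$ is a profile of the form \eqref{2.1} in the variable $u$. With $j=j(x)$, we have $-1\le S\le j^3$, and $S\ge(j-1)^2-1$ if $j>J$. Hence
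\begin{equation}\label{4.5}
\theta^{-8}e^{-S/2}\le N_J\text{ everywhere},\qquad\theta^{-8}e^{-S}\le\epsilon_j:=e^{-j^2/2}\text{ if }j=j(x)>J.
\end{equation}

Theorem \ref{t4} is proved by a continuity argument. Its hypothesis is that $f$ exists on $[0,\tau]$ and, on this interval,
\begin{equation}\label{4.6}
f\le2W\text{ everywhere},\qquad f\ge m/8\text{ on }\{\nu\ge1,\ |u|\le1/4\}.
\end{equation}
Since $m\ge\nu$, it follows from \eqref{4.5} and \eqref{4.6} that
\begin{equation}\label{4.7}
f\le4H(\epsilon_j+m)\jb u^{-8}\text{ if }j=j(x)>J,\qquad f\le8Hm\jb u^{-8}\text{ if }\nu\ge1/2.
\end{equation}

The first proposition says that the clouds stay almost Maxwellian wherever collisions are frequent.

\begin{proposition}\label{p4}
There is $T_0=T_0(H)\in(0,1)$ such that, if $J$ is large and \eqref{4.6} holds on $[0,\tau]$ with $\tau\le T_0$, then
\begin{equation}\label{4.8}
\big|f/m-e^{-|u|^2}\big|\le e^{-R^2}\qquad\text{for }t\le\tau,\quad\nu(x)\ge1,\quad|u|\le R.
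\end{equation}
\end{proposition}

The second one gives the barrier. For $\lambda>0$, let $T=\lambda^{-1}\log2$ and $\beta(t)=e^{-\lambda t}/8$, so that $1/16\le\beta\le1/8$ on $[0,T]$. Put
\begin{gather*}
\Psi_1=He^{\lambda t}(\theta^2+|v|^2)^{-4}e^{-\beta|v|^2},\qquad\Psi_2=He^{\lambda t}(\theta^2+|v|^2)^{-4}e^{-S},\\
\Phi=He^{\lambda t}\chi m\jb u^{-8}e^{-\beta|u|^2},\qquad F=\min\{\Psi_1,\Psi_2\}+\Phi.
\end{gather*}
Here $\Phi$ bounds the clouds, $\Psi_2$ bounds the gas that is being absorbed, and $\Psi_1$ bounds the particles that are too fast to be absorbed in the given layer. Observe that $F\le W$ on $[0,T]$.

\begin{proposition}\label{p5}
If $J$ is large, there is $\lambda=\lambda(H,J)$, with $T\le T_0$, such that the following is true. If \eqref{4.6} holds on $[0,\tau]$ with $\tau\le T$, then $f\le F$ on $[0,\tau]$.
\end{proposition}

\subsection{Proof of Proposition \ref{p4}}
Fix a cell with center $y\in\cC_j$, and omit the index $j$ in $n_j,\ell_j,\theta_j$. Below, $o(1)$ tends to zero as $j\to\infty$, uniformly in all other variables. If $x_0$ is in this cell and $\nu(x_0)\ge1/2$, then $|x_0-y|^2\le Nj\ell^2$. Since $\theta/\ell=2^{-j}$, for such $x_0$,
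\begin{equation}\label{4.9}
|x-x_0|\le(R+2)\theta\quad\Longrightarrow\quad x\in B_{j^2\ell/2}(y),\quad m(x)=(1+o(1))m(x_0).
\end{equation}

\textit{Step 1: relative entropy.} For $|t|\le1$ and $x\in B_{j^2\ell}(y)$, consider
$$
M(t,x,v)=n\theta^{-3}\exp\big(-|v|^2/\theta^2-|x-y-tv|^2/\ell^2\big).
$$
We have $YM=0$, and $\log M$ is a combination of $1$, $v$, $|v|^2$ for fixed $(t,x)$. Thus $M$ solves \eqref{1.1}. Moreover, $f(0)=M(0)$ in $B_{j^2\ell}(y)\times\bR^3$. The function
$$
\cE=f\log(f/M)-f+M\ge(\sqrt f-\sqrt M)^2
$$
satisfies $Y\cE=\cQ(f,f)\log(f/M)$. By the conservation laws and the H-theorem, the integral of the right-hand side in $v$ is nonpositive. With $\zeta(x)=\chi_0(2(x-y)/(j^2\ell))$, we get
\begin{equation}\label{4.10}
\int\zeta\,\cE(t)\,dxdv\le\int_0^t\!\!\int|v|\,|D\zeta|\,\cE\,dxdvds.
\end{equation}

On the support of $D\zeta$ we have $j^2\ell/2\le|x-y|\le j^2\ell$. There $m\le\epsilon_j$, and so $f\le8H\epsilon_j\jb u^{-8}\le1$ by \eqref{4.7}. From
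$$
\tfrac12|x-y|^2-|v|^2\le|x-y-tv|^2\le2|x-y|^2+2|v|^2
$$
we also get $M\le\epsilon_je^{-|u|^2/2}$ and $\log(1/M)\le2j^4+2|u|^2$. Therefore, on this set,
$$
\cE\le f\log(1/M)+M\le Nj^4\epsilon_j\jb u^{-6}.
$$
As $|v||D\zeta|\le|u|$ and $dv=\theta^3du$, \eqref{4.10} yields
\begin{equation}\label{4.11}
\int_{B_{j^2\ell/2}(y)\times\bR^3}(\sqrt f-\sqrt M)^2\,dxdv\le Nj^4\theta^3\epsilon_j\le\epsilon_j,\qquad t\le\tau.
\end{equation}

\textit{Step 2: a lower bound on a larger set.} We claim that, if $T_0$ is small, then
\begin{equation}\label{4.12}
f\ge m/8\qquad\text{for }t\le\tau,\quad\nu\ge1/2,\quad|u|\le1/4.
\end{equation}
In view of \eqref{4.6}, only the points $x_0$ with $1/2\le\nu(x_0)\le1$ have to be considered. By \eqref{4.9}, $f(0)\ge m(x_0)/4$ in $B_\theta(x_0)\times B_\theta$. By \eqref{4.7}, \eqref{4.9}, and \eqref{2.2},
$$
\tr A[f]\le Nm(x_0)\theta^{5+\gamma}\le N\theta^2\qquad\text{for }|x-x_0|\le2\theta,\quad|v|\le\theta.
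$$
We apply Lemma \ref{lA3} with $t_0=0$, $v_0=0$, and $r=r'=\theta$. Its condition holds if $2NT_0\le1/8$, and \eqref{4.12} follows.

\textit{Step 3: the scale of the mean free path.} Let $t_0\in[0,\tau]$ and $\nu_0:=\nu(x_0)\ge1$. In $B_{j^2\ell}(y)\times\bR^3$, extend $f$ to $-1\le t<0$ by $f=M$. The extension is continuous and solves \eqref{1.1} classically on both sides of $t=0$, so it solves the equation weakly. By \eqref{2.4}, the same is true of
$$
\widetilde f(s,\xi,u)=m(x_0)^{-1}f\big(t_0+s/\nu_0,\ x_0+\theta\xi/\nu_0,\ \theta u\big)
$$
in $(-1,0]\times B_{R+2}\times\bR^3$. Define $\widetilde M$ in the same way. By \eqref{4.9} and the formula for $M$, in this set,
\begin{equation}\label{4.13}
\widetilde M=\exp\big(-|u|^2+o(1)\jb u^2\big).
\end{equation}
We use \eqref{4.7}, \eqref{4.9}, \eqref{4.12} for $t\ge0$, and \eqref{4.13} for $t<0$, and obtain
$$
\tfrac1{16}1_{|u|\le1/4}\le\widetilde f\le N\jb u^{-8}.
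$$
By \eqref{1.3} and \eqref{2.2}, for $|u|\le R+1$ we have
$$
N^{-1}I\le A[\widetilde f]\le NI,\qquad|b[\widetilde f]|+c[\widetilde f]\widetilde f\le N.
$$

Let $|u_0|\le R$ and $z_0=(0,0,u_0)$. By \eqref{1.2} and Theorem \ref{tA2} $(i)$, $\widetilde f$ is bounded in $C^\alpha(Q_{1/2}(z_0))$, where $\alpha$ and the bound depend only on $\gamma$ and $H$. The same argument applies to $\widetilde M$. Hence, if $|\widetilde f-\widetilde M|(z_0)\ge e^{-R^2}/2$, then
$$
\int_{Q_{1/2}(z_0)}\Big(\sqrt{\widetilde f}-\sqrt{\widetilde M}\Big)^2\,dsd\xi du\ge N^{-1}.
$$
However, by \eqref{4.11}, this integral is at most
$$
m(x_0)^{-1}\nu_0^3\theta^{-6}\epsilon_j\le e^{Nj-j^2/2}=o(1).
$$
Thus $|\widetilde f-\widetilde M|(z_0)<e^{-R^2}/2$ for large $J$. Together with \eqref{4.13}, this proves \eqref{4.8}. \qed

\subsection{Proof of Proposition \ref{p5}}
Let $\cL h=Yh-\cQ(f,h)$, so that $\cL f=0$. We write $j=j(x)$ and take $\lambda$ so large that $T\le T_0$.

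\textit{Step 1: transport terms.} Since $|D\theta|\le1$,
$$
|v\cdot D_x\log(\theta^2+|v|^2)^{-4}|\le\frac{8\theta|v|}{\theta^2+|v|^2}\le4.
$$
By this and the identity $\beta'=-\lambda\beta$,
\begin{equation}\label{4.14}
Y\Psi_1\ge(\lambda-4)(1+\beta|v|^2)\Psi_1,\qquad Y\Psi_2\ge(\lambda-4-|v\cdot D_xS|)\Psi_2.
\end{equation}
In a cell, $\theta$ is constant, and $|v\cdot D\log m|\le4j^22^{-j}|u|\le1+\beta|u|^2$. On the support of $D\chi$ we have $m\le n_j\theta^{-3}e^{-j^4}$ and $|v\cdot D\chi|\le|u|$, whence
$$
m\,|v\cdot D\chi|\,e^{-\beta|u|^2}\le e^{-j^3-\beta|v|^2}\le\theta^{-8}\min\{e^{-\beta|v|^2},e^{-S}\}.
$$
It follows that
\begin{equation}\label{4.15}
Y\Phi\ge(\lambda-1)(1+\beta|u|^2)\Phi-\min\{\Psi_1,\Psi_2\}.
\end{equation}

\textit{Step 2: the supersolution property.} We claim that, for large $\lambda$ and $i=1,2$,
\begin{equation}\label{4.16}
\cL(\Psi_i+\Phi)\ge0\quad\text{at every point where}\quad f>F=\Psi_i+\Phi.
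\end{equation}
By \eqref{4.15}, it is enough to check that, at such a point,
\begin{equation}\label{4.17}
\cL\Psi_i\ge\Psi_i,\qquad\cQ(f,\Phi)\le(\lambda-1)(1+\beta|u|^2)\Phi.
\end{equation}
As functions of $u$, the functions $\Psi_1$, $\Psi_2$, $\Phi$ are nonnegative multiples of profiles with rates $\beta\theta^2$, $0$, $\beta$, respectively. If $i=2$, then $\beta|v|^2\le S\le j^3$. So in that case, by Proposition \ref{p3} $(iii)$,
\begin{equation}\label{4.18}
|v|\le j^2,\qquad|v\cdot D_xS|\le\begin{cases}1+Nj^{12}2^j|v|&\text{in the cores},\\ N_J&\text{elsewhere}.\end{cases}
\end{equation}
The constant $N_J$ accounts for the empty layer $U_J$.

\textit{Case $\nu(x)<1$.} By \eqref{4.5} and \eqref{4.6}, $\theta^{3+\gamma}f(t,x,\cdot)\le N_J\jb u^{-8}$. Then \eqref{2.4} and Proposition \ref{p2} $(i)$ give
\begin{gather*}
\cQ(f,\Psi_1)\le N_J(1+\beta|v|^2)\Psi_1,\qquad\cQ(f,\Psi_2)\le N_J\Psi_2,\\
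\cQ(f,\Phi)\le N_J(1+\beta|u|^2)\Phi.
\end{gather*}
The point $x$ is not in a core. Hence \eqref{4.17} follows from \eqref{4.14} and \eqref{4.18}, provided that $\lambda$ is large in terms of $N_J$.

\textit{Case $\nu(x)\ge1$.} Here $\chi=1$. If $|u|\le R$, then $f\le2me^{-|u|^2}\le\Phi$ by \eqref{4.8} and \eqref{4.1}, which contradicts $f>F$. Thus $|u|>R$. By \eqref{4.7} and \eqref{4.8}, Proposition \ref{p2} $(ii)$ applies to $f/m$ as a function of $u$. With \eqref{2.4}, we get
$$
\cQ(f,P)\le-\nu|u|^\gamma P=-m\theta^3|v|^\gamma P,\qquad P=\Psi_1,\Psi_2,\Phi.
$$
This gives \eqref{4.17} unless $i=2$ and $x$ is in a core. In that remaining case, $|v|\le j^2$ and $-4\le\gamma-1<0$, so that
$$
m\theta^3|v|^\gamma\ge e^{-36}n_jj^{-8}|v|=e^{-36}j^{13}2^j|v|\ge|v\cdot D_xS|-1.
$$
By \eqref{4.14}, $\cL\Psi_2\ge(\lambda-5)\Psi_2$. The claim \eqref{4.16} is proved.

\textit{Step 3: comparison.} We have $S=0$ wherever $\psi_{J-1}<1$, and $\theta\le1$. So \eqref{4.1} and \eqref{4.2} show that $f\le F$ at $t=0$. By \eqref{4.6} and \eqref{2.2}, there is $\kappa>0$, which may depend on $k$, such that $p=e^{\kappa t}\jb v^2$ satisfies $\cL p>0$ on $[0,\tau]$.

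Suppose that $f>F$ somewhere. Since $f$ is bounded, for some $\delta>0$ the function $f-F-\delta p$ vanishes for the first time at a point $z_0$ with $t_0\in(0,\tau]$. Choose $i$ with $F=\Psi_i+\Phi$ at $z_0$. The smooth function $h=f-\Psi_i-\Phi-\delta p$ is nonpositive for $t\le t_0$ and vanishes at $z_0$. Hence $\cL h(z_0)\ge0$. On the other hand, \eqref{4.16} gives $\cL h(z_0)\le-\delta\cL p(z_0)<0$. This contradiction finishes the proof. \qed

\subsection{Proof of Theorem \ref{t4}}
Take $\lambda$ and $T$ from Proposition \ref{p5}; they do not depend on $k$. Let $T^*$ be the existence time from Theorem \ref{tA1}. If \eqref{4.6} holds on $[0,\tau]$, where $\tau\le T$ and $\tau<T^*$, then Propositions \ref{p4} and \ref{p5} improve it to
\begin{equation}\label{4.19}
f\le F\le W\text{ everywhere},\qquad f\ge m/2\text{ on }\{\nu\ge1,\ |u|\le1/4\}.
\end{equation}
We used here that $e^{-1/16}-e^{-1}>1/2$. The bounds \eqref{4.19} are true at $t=0$. The function $t\mapsto\jb v^8f(t)$ is continuous with values in $L_\infty$, and $\inf\jb v^8W>0$ for our fixed $k$. Therefore \eqref{4.19} holds on all of $[0,T]\cap[0,T^*)$. By \eqref{4.5},
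$$
\min\{\Psi_1,\Psi_2\}\le(\Psi_1\Psi_2)^{1/2}\le N_Je^{-|v|^2/32}.
$$
Thus \eqref{4.19} implies \eqref{4.3} and \eqref{4.4}. It also shows that $\jb v^9f$ is bounded, so $T^*>T$ by Theorem \ref{tA1} $(iii)$. \qed

\section{Proof of Theorem \ref{main}}\label{s5}

Let $J$, $T$, $f^k$, and $G$ be as in Theorem \ref{t4}. Constants may now depend on $J$ and $\Sigma$, but not on $k$.

\textit{Step 1: compactness away from $\Sigma$.} Call $x_0\notin\Sigma$ \emph{good} if, for every $t\in(0,T)$, there are a neighborhood $U\Subset(0,T)\times(\bT^3\setminus\Sigma)$ of $(t,x_0)$, a ball $B\subset\bR^3$, and $\delta>0$ such that $f^k\ge\delta$ in $U\times B$ for all large $k$. By \eqref{4.4}, the centers of the cells are good.

For such $U$, by \eqref{4.3} and Lemma \ref{lA4}, the sequence $f^k$ is precompact in $C^\infty_{\mathrm{loc}}(U\times\bR^3)$. Every limit $f$ is nonnegative and satisfies $Yf\ge A[f]:D_v^2f$ with a smooth positive definite matrix $A[f]$. By the strong maximum principle \cite{Bo69}, a zero of $f$ would propagate to all velocities at the same $(t,x)$, which is impossible as $f\ge\delta$ in $U\times B$. So every limit is positive, and hence
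\begin{equation}\label{5.1}
\liminf_{k\to\infty}\,\min_{\cK}f^k>0\qquad\text{for every compact }\cK\subset U\times\bR^3.
\end{equation}

We show that, if $x_0$ is good and the segment $[x_0,x_1]$ avoids $\Sigma$, then $x_1$ is good. Fix $t_1\in(0,T)$, and let $U$ correspond to $(t_1,x_0)$. Take $r>0$ such that $[t_1-r,t_1]\times\overline{B_r(x_0)}\subset U$ and $d>5r$ on the segment. For small $\tau>0$, put
$$
t_0=t_1-\tau,\qquad v_0=(x_1-x_0)/\tau,\qquad r'=r/\tau.
$$
We use Lemma \ref{lA3} on a time interval slightly longer than $\tau$. In the set considered there, $x$ is within distance $4r$ of the segment and $|v|\le N/\tau$. So $\tr A[f^k]\le N\tau^{-2}$ by \eqref{4.3} and \eqref{2.2}, with $N$ independent of $\tau$. The condition of the lemma reduces to $N\tau r^{-2}\le1/8$, which holds for small $\tau$. The lower bound at time $t_0$ is provided by \eqref{5.1}. We conclude that the functions $f^k$ with large $k$ are uniformly positive near $(t_1,x_1,v_0)$. Thus $x_1$ is good.

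Given $x\notin\Sigma$, move straight toward a nearest point of $\Sigma$ until $d=1.5\,r_j$, with $j$ large. By Proposition \ref{p3} $(i)$, one more segment avoiding $\Sigma$ leads to a center. Hence every $x\notin\Sigma$ is good. After passing to a subsequence, $f^k$ converges in $C^\infty_{\mathrm{loc}}$ to a positive classical solution $f\le G$ in $(0,T)\times(\bT^3\setminus\Sigma)\times\bR^3$. We set $f(0)=f_0$, and $f=0$ for $x$ in the null set $\Sigma$.

\textit{Step 2: the assertions $(i)$--$(iv)$.} We have $s|\log s|\le s\log(2+s)+N\sqrt s$, and the right-hand side is increasing. Denote its value at $s=G$ by $G_1$. Since $n_j\theta_j\le1$, direct integration gives
\begin{equation}\label{5.2}
\int(G+G_1)\,dv\le N+N\sum_{j>J}jn_j1_{U_j},\qquad\int|v|^pG\,dv\le N(p),\quad p\ge1.
\end{equation}
By Assumption \ref{as1},
\begin{equation}\label{5.3}
|U_j|\le N2^{-j}j^{-24},\qquad\text{so that}\qquad jn_j|U_j|\le Nj^{-2}.
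\end{equation}
Hence $\jb v^3G+G_1$ is integrable on $\bT^3\times\bR^3$. Now $(iii)$ follows from the bound $f\le G$ and \eqref{5.2}, and $(iv)$ follows by dominated convergence.

By \eqref{4.2}, $f_0=g$ where $d\ge4r_J$. The integral in $(i)$ is at most
$$
N|\{d<4r_J\}|+N\sum_{j>J}jn_j|U_j|,
$$
where $N$ does not depend on $J$. So $(i)$ holds if $J$ is large.

Let $x_0\in\Sigma$. As $\Sigma$ has empty interior, any ball centered at $x_0$ contains points with $d=1.5\,r_j$ for all large $j$. By Proposition \ref{p3} $(i)$, there are $y_j\in\cC_j$ with $y_j\to x_0$. The bound \eqref{4.4} passes to $f$ for every $t<T$. Thus the mass density is at least $n_j/N$ in $B_{\ell_j}(y_j)$, and
$$
\int_{B_{\ell_j}(y_j)\times B_{\theta_j/4}}f^2(t)\,dxdv\ge N^{-1}n_j^2\ell_j^3\theta_j^{-3}\to\infty.
$$
This proves $(ii)$.

\textit{Step 3: $f$ is a weak solution across $\Sigma$.} The smooth solutions $f^k$ satisfy \eqref{1.4} and \eqref{1.5}. Since $|f^k\log f^k|\le G_1$, we obtain \eqref{1.4} for $f$ from the dominated convergence theorem and Fatou's lemma. We also see that the dissipation integrals of $f^k$ are bounded uniformly in $k$.

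The left-hand side of \eqref{1.5} passes to the limit by dominated convergence. The integrands on the right-hand side converge a.e.\ and are bounded by
$$
N\Big(\frac{a(v-v_*)\Xi^k\cdot\Xi^k}{f^kf^k_*}\Big)^{1/2}\big(|v-v_*|^{\gamma+4}GG_*\big)^{1/2},
$$
where $\Xi^k$ corresponds to $f^k$. The first factor is bounded in $L_2$ uniformly in $k$. The second one is a fixed $L_2$ function. Indeed, $\gamma+4\ge1$, and so by \eqref{5.2},
$$
\int|v-v_*|^{\gamma+4}GG_*\,dvdv_*\le N\int G\,dv\int|v|^{\gamma+4}G\,dv\le N\int G\,dv.
$$
Vitali's theorem now gives \eqref{1.5} for $f$.

Continuity in $L_1$ at $t>0$ follows from the bound $f\le G$. By this bound and \eqref{1.5}, $f(t)\to f_0$ weakly in $L_1$ as $t\to0$. Let $\bar f=(f(t)+f_0)/2$. Since $(s\log s)''\ge1/G$ for $0<s\le G$,
$$
\int\frac{(f(t)-f_0)^2}{4G}\,dxdv\le\int\big(f(t)\log f(t)+f_0\log f_0-2\bar f\log\bar f\big)\,dxdv.
$$
The right-hand side tends to zero by \eqref{1.4} and the weak lower semicontinuity of the entropy. By the Cauchy-Schwarz inequality, $f(t)\to f_0$ in $L_1$.

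Finally, \eqref{1.6} holds classically for $x\notin\Sigma$. We test it with $(1-\psi_j)\varphi$, where $\varphi\ge0$ is smooth and compactly supported, and let $j\to\infty$. The term containing $D\psi_j$ tends to zero, because $\Theta(f)$ is bounded and $\|D\psi_j\|_{L_1}\le N2^j|U_j|\to0$ by \eqref{5.3}. The functions $A[f]$, $b[f]$, $c[f]$ are locally integrable, since $\jb v^2f$ is integrable. So all the terms except the one with $\Theta''$ converge by dominated convergence. That last term has a sign and $1-\psi_j\uparrow1$ a.e., so it converges by monotone convergence, and its limit is finite. This proves \eqref{1.6} and completes the proof. \qed

\appendix
\section{}

The first result combines Theorems 1.1 and 1.3--1.5 of \cite{HST19}. Continuous periodic data that are not identically zero are well distributed in the sense of that paper, and the solution is periodic by uniqueness.

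\begin{theorem}[\cite{HST19}]\label{tA1}
Let $\gamma\in[-3,0)$, $f_0\ge0$, $f_0\not\equiv0$, and $e^{|v|^2/4}f_0\in H^n(\bT^3\times\bR^3)$ for all $n$. Then there are $T^*\in(0,\infty]$ and a solution $f\in C^\infty([0,T^*)\times\bT^3\times\bR^3)$ to Eq.~\eqref{1.1} with $f(0)=f_0$ such that:

$(i)$ on compact subsets of $[0,T^*)$, all the derivatives of $f$ decay faster than any power of $|v|$, uniformly in $(t,x)$;

$(ii)$ on compact subsets of $(0,T^*)$, one has $f\ge N^{-1}\exp(-N\jb v^5)$;

$(iii)$ if $T^*<\infty$, then $\jb v^9f$ is unbounded on $[0,T^*)\times\bT^3\times\bR^3$.
\end{theorem}

Properties $(i)$ and $(ii)$ justify the entropy computations for $f^k$.

For $z_0=(t_0,x_0,v_0)$, let
$$
Q_r(z_0)=\{t_0-r^2<t\le t_0,\ |x-x_0-(t-t_0)v_0|<r^3,\ |v-v_0|<r\}.
$$
Below, H\"older norms are taken with respect to the Euclidean distance. Part $(i)$ is the H\"older estimate of \cite{GIMV}. Part $(ii)$ is a weak form of the Schauder estimate in Section 2 of \cite{HS20}.

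\begin{theorem}[\cite{GIMV,HS20}]\label{tA2}
Let $|v_0|\le\Lambda$, and let $A$ be a measurable symmetric matrix with $\Lambda^{-1}I\le A\le\Lambda I$ in $Q_1(z_0)$.

$(i)$ If $h$ is a bounded weak solution to $Yh=\dv_v(AD_vh)+b\cdot D_vh+s$ in $Q_1(z_0)$, with $D_vh\in L_2$ and $|b|\le\Lambda$, then
$$
\|h\|_{C^\alpha(Q_{1/2}(z_0))}\le N\big(\|h\|_{L_\infty(Q_1(z_0))}+\|s\|_{L_\infty(Q_1(z_0))}\big),
$$
where $\alpha\in(0,1)$ and $N$ depend only on $\Lambda$.

$(ii)$ If $h$ is smooth, $Yh=A:D_v^2h+s$, and $\|A\|_{C^\alpha(Q_1(z_0))}\le\Lambda$ for some $\alpha\in(0,1)$, then
$$
\|(D_vh,D_v^2h)\|_{C^{\alpha/3}(Q_{1/2}(z_0))}\le N(\alpha,\Lambda)\big(\|h\|_{L_\infty(Q_1(z_0))}+\|s\|_{C^\alpha(Q_1(z_0))}\big).
$$
\end{theorem}

\begin{lemma}[cf.\ \cite{HST20}]\label{lA3}
Let $f\ge0$ be smooth and satisfy $Yf\ge A:D_v^2f$, where $A\ge0$ and $\tr A\le\Lambda$, in
$$
\cK=\{t_0\le t\le t_0+\tau,\ |x-x_0-(t-t_0)v|\le r,\ |v-v_0|\le r'\}.
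$$
Suppose that $f(t_0)\ge\delta>0$ in $B_r(x_0)\times B_{r'}(v_0)$ and $\Lambda(\tau(r')^{-2}+\tau^3r^{-2})\le1/8$. Then $f\ge\delta/2$ at the points of $\cK$ with $|x-x_0-(t-t_0)v|\le r/4$ and $|v-v_0|\le r'/4$.
\end{lemma}

\begin{proof}
The function
$$
p=1-\frac{|x-x_0-(t-t_0)v|^2}{r^2}-\frac{|v-v_0|^2}{(r')^2}-\frac{t-t_0}{4\tau}
$$
satisfies $Yp=-1/(4\tau)\le A:D_v^2p$ in $\cK$. We have $\delta p\le f$ at $t=t_0$, and $p\le0$ on the lateral boundary of $\cK$. By the weak maximum principle, $f\ge\delta p$ in $\cK$.
\end{proof}

The last lemma is a version of the smoothing theorem of \cite{HS20} that is local in $(t,x)$. We include the argument, which uses the change of variables from \cite{CSS}.

\begin{lemma}\label{lA4}
Let $f$ be a solution from Theorem \ref{tA1}, and let $U\subset(0,T^*)\times\bT^3$ be open. Suppose that
$$
\delta1_{B_\delta(v_1)}(v)\le f\le\delta^{-1}e^{-\delta|v|^2}\qquad\text{in }U\times\bR^3.
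$$
Then, for any $U'\Subset U$, each derivative of $f$ is bounded in $U'\times\bR^3$ by a constant depending only on its order, $\delta$, $v_1$, $U$, and $U'$.
\end{lemma}

\begin{proof}
Given $v_0$, define a symmetric matrix $A_0$ by $A_0\xi\cdot\xi=\jb{v_0}^\gamma(|\xi|^2+|v_0\times\xi|^2)$. By \eqref{1.3} and the two bounds for $f$, we have $N^{-1}A_0\le A[f]\le NA_0$ for $|v-v_0|\le1$. Consider the substitution
$$
(t,x,v)\mapsto\big(t_0+r^2t,\ x_0+r^2tv_0+r^3A_0^{1/2}x,\ v_0+rA_0^{1/2}v\big),\qquad r=N^{-1}\jb{v_0}^{-N},
$$
with $N$ large. It preserves the form of the equations in Theorem \ref{tA2} and makes their constant $\Lambda$ independent of $v_0$. Hence the estimates of that theorem apply to the operator $Y-A[f]:D_v^2$ near every point, with fixed exponents and with constants that grow polynomially in $v_0$. For part $(ii)$, this requires the local H\"older norms of $A[f]$ to grow polynomially.

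Call $h$ \emph{controlled} if, for some $\alpha>0$, every $p$, and every $U'\Subset U$, the norm of $\jb v^ph$ in $C^\alpha(U'\times\bR^3)$ is bounded by a constant of the kind allowed in the lemma. If $h$ is controlled, then $A[h]$ and $c[h]$ have polynomially growing local H\"older norms. By Theorem \ref{tA2} $(i)$, $f$ is controlled. By part $(ii)$, so are $D_vf$ and $D_v^2f$.

Suppose that $D^\kappa f$, $D_vD^\kappa f$, and $D_v^2D^\kappa f$ are controlled for all multi-indices $\kappa$ in $(x,v)$ with $|\kappa|\le n$. Let $h$ be an $n$th order derivative of $f$ in $x$, and put $\Delta_\xi h=h(t,x+\xi,v)-h(t,x,v)$. Assume that, for some $s\in[0,1]$, the functions $|\xi|^{-s}\jb v^p\Delta_\xi h$ are bounded for all $p$, locally in $U$ and uniformly for small $\xi$. This is true for $s=0$. By the product rule and the induction hypothesis, $(Y-A[f]:D_v^2)\Delta_\xi h$ obeys the same bounds. By Theorem \ref{tA2} $(i)$, the functions $|\xi|^{-s}\Delta_\xi h$ are controlled uniformly in $\xi$, with an exponent $\alpha$ independent of $s$. As in Lemma 5.6 of \cite{CC}, we may then replace $s$ by $\min\{1,s+\alpha/2\}$. After finitely many steps we reach $s=1$ and find that $D_xh$ is controlled.

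Every other derivative of order $n+1$ contains a differentiation in $v$ and is controlled by the induction hypothesis. Therefore, for $|\kappa|=n+1$, the function $(Y-A[f]:D_v^2)D^\kappa f$ is controlled. Theorem \ref{tA2} $(ii)$ completes the induction. The derivatives in $t$ are recovered from the equation.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AV04} R. Alexandre, C. Villani, On the Landau approximation in plasma physics, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 21 (2004).

\bibitem{Al18} N. Alon, Uniformly discrete forests with poor visibility, Combin. Probab. Comput. 27 (2018).

\bibitem{BGGL} C. Bardos, I. Gamba, F. Golse, C. D. Levermore, Global solutions of the Boltzmann equation over $\bR^D$ near global Maxwellians with small mass, Comm. Math. Phys. 346 (2016).

\bibitem{BCG26} J. Bedrossian, J. Chen, M. P. Gualdani, S. Ji, V. Vicol, J. Yang, Finite time singularities in the Landau equation with very hard potentials, arXiv:2602.05981.

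\bibitem{BGS} J. Bedrossian, M. P. Gualdani, S. Snelson, Non-existence of some approximately self-similar singularities for the Landau, Vlasov-Poisson-Landau, and Boltzmann equations, arXiv:2105.03942.

\bibitem{BS13} \'E. Bernard, F. Salvarani, On the exponential decay to equilibrium of the degenerate linear Boltzmann equation, J. Funct. Anal. 265 (2013).

\bibitem{Bo69} J.-M. Bony, Principe du maximum, in\'egalit\'e de Harnack et unicit\'e du probl\`eme de Cauchy pour les op\'erateurs elliptiques d\'eg\'en\'er\'es, Ann. Inst. Fourier 19 (1969).

\bibitem{CC} L. Caffarelli, X. Cabr\'e, Fully nonlinear elliptic equations, Amer. Math. Soc., 1995.

\bibitem{CSS} S. Cameron, L. Silvestre, S. Snelson, Global a priori estimates for the inhomogeneous Landau equation with moderately soft potentials, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 35 (2018).

\bibitem{CL26} S. Chaturvedi, J. Luk, Linear stability of traveling Maxwellians for Landau equation with very soft potentials, arXiv:2608.18407.

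\bibitem{DGGL} L. Desvillettes, W. Golding, M. P. Gualdani, A. Loher, Production of the Fisher information for the Landau-Coulomb equation with $L^1$ initial data, arXiv:2410.10765.

\bibitem{DY22} H. Dong, T. Yastrzhembskiy, Global $L_p$ estimates for kinetic Kolmogorov-Fokker-Planck equations in nondivergence form, Arch. Ration. Mech. Anal. 245 (2022).

\bibitem{DY24} H. Dong, T. Yastrzhembskiy, Global $L_p$ estimates for kinetic Kolmogorov-Fokker-Planck equations in divergence form, SIAM J. Math. Anal. 56 (2024).

\bibitem{GHS26} W. Golding, C. Henderson, L. Silvestre, Pointwise bounds and obstructions to blowup for the Landau and Boltzmann equations, arXiv:2605.20426.

\bibitem{GGIV} F. Golse, M. P. Gualdani, C. Imbert, A. Vasseur, Partial regularity in time for the space homogeneous Landau equation with Coulomb potential, Ann. Sci. \'Ec. Norm. Sup\'er. 55 (2022).

\bibitem{GIMV} F. Golse, C. Imbert, C. Mouhot, A. Vasseur, Harnack inequality for kinetic Fokker-Planck equations with rough coefficients and application to the Landau equation, Ann. Sc. Norm. Super. Pisa Cl. Sci. 19 (2019); arXiv:1607.08068.

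\bibitem{GS25} N. Guillen, L. Silvestre, The Landau equation does not blow up, Acta Math. 234 (2025).

\bibitem{HZ26} Z. Hao, X. Zhang, Harnack estimates for nondivergence kinetic equations, arXiv:2609.15534.

\bibitem{HS20} C. Henderson, S. Snelson, $C^\infty$ smoothing for weak solutions of the inhomogeneous Landau equation, Arch. Ration. Mech. Anal. 236 (2020).

\bibitem{HST19} C. Henderson, S. Snelson, A. Tarfulea, Local existence, lower mass bounds, and a new continuation criterion for the Landau equation, J. Differential Equations 266 (2019); arXiv:1712.07111.

\bibitem{HST20} C. Henderson, S. Snelson, A. Tarfulea, Local solutions of the Landau equation with rough, slowly decaying initial data, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 37 (2020).

\bibitem{Ji24} S. Ji, Dissipation estimates of the Fisher information for the Landau equation, arXiv:2410.09035.

\bibitem{KGH} J. Kim, Y. Guo, H. J. Hwang, An $L^2$ to $L^\infty$ framework for the Landau equation, Peking Math. J. 3 (2020).

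\bibitem{Li94} P.-L. Lions, On Boltzmann and Landau equations, Philos. Trans. Roy. Soc. London Ser. A 346 (1994).

\bibitem{M18} C. Mouhot, De Giorgi-Nash-Moser and H\"ormander theories: new interplays, Proceedings of the International Congress of Mathematicians, Rio de Janeiro, 2018.

\bibitem{OA26} OpenAI, Nonuniqueness for the periodic hard-sphere Boltzmann equation, preprint, 2026, github.com/openai/math.

\bibitem{SW16} Y. Solomon, B. Weiss, Dense forests and Danzer sets, Ann. Sci. \'Ec. Norm. Sup\'er. 49 (2016).

\bibitem{V96} C. Villani, On the Cauchy problem for Landau equation: sequential stability, global existence, Adv. Differential Equations 1 (1996).

\bibitem{V98} C. Villani, On a new class of weak solutions to the spatially homogeneous Boltzmann and Landau equations, Arch. Rational Mech. Anal. 143 (1998).

\end{thebibliography}

\end{document}
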